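\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\hG}{\widehat G}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}\newtheorem{lem}[thrm]{Lemma}\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thrm]{Definition}\newtheorem{rem}[thrm]{Remark}
\setlist[enumerate]{label=(\arabic*)}

\begin{document}
\title{Non-equilibrium steady states for networks of rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
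\noindent
Cuneo, Eckmann and Poquet ({\em Nonlinearity}, 28, 2397--2421, 2015) and Cuneo and Eckmann ({\em Comm. Math. Phys.}, 345, 185--221, 2016) showed that chains of three and of four rotors between two heat baths have a steady state.
We treat rotors on a finite connected graph of any size and shape, with trigonometric potentials and arbitrary positive temperatures.
Under an explicit non-degeneracy condition, we prove that there is a unique steady state, that it has Gaussian tails, and that it is approached at a stretched exponential rate.
For the XY model, the condition holds on every graph, wherever the baths are placed, for almost all couplings.
It holds for all nonzero couplings on a box in $\Z^d$ with baths on two opposite faces.
In a network, fast rotors can escape friction by cancelling each other's forces. We show that they are then slowed down by the noise.
\end{abstract}

\section{Introduction}

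A body held between reservoirs at different temperatures is expected to settle into a stationary state that carries a flow of heat.
For anharmonic mechanical models no formula for this state is available, and even its existence has to be proved.
The reservoirs touch only a few particles, so one must show that energy stored deep inside the system finds its way out again.

In this paper we do so for rotors on a finite graph, some of which are coupled to Langevin heat baths.
For the networks that we call {\em separated} (Definition \ref{def:sep}), we establish the following properties:
\begin{enumerate}[label=P\arabic*:]
\item The dynamics has exactly one invariant probability measure. It has a smooth density and full support.
\item Under this measure, the momenta have Gaussian tails.
\item From every initial condition, the law of the system converges to this measure in total variation at a stretched exponential rate.
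\end{enumerate}
Neither the couplings nor the temperature differences are assumed to be small.

\paragraph{Networks of oscillators}
For chains of anharmonic oscillators, the problem was solved in \cite{EPR,RT,Car} when the interaction grows at least as fast as the pinning. Cuneo, Eckmann, Hairer and Rey-Bellet \cite{CEHR} extended this to networks.
The growth condition makes a highly excited particle shake its neighbours hard.
Without it, such a particle almost decouples, as Hairer and Mattingly \cite{HM} showed by averaging over its fast motion.
Rotors, a standard model in numerical work on Fourier's law \cite{LLP}, are an extreme case, because all forces between them are bounded.

\paragraph{Chains of rotors}
Averaging was used to construct the steady state for three rotors in \cite{CEP}, and for four rotors in \cite{CE4}, where a resonance between the two middle rotors has to be dealt with.
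In both cases the convergence rate is $\exp(-ct^{1/2})$; see \cite{CP} for lower bounds.
For longer chains with friction but no noise, the rate of dissipation was studied in \cite{CEW,DLS}.
The picture in \cite{CEW} is that a rotor with momentum $\nu$ at distance $m$ from a bath displaces the damped rotor by about $\nu^{-2m}$, and therefore loses energy at the rate $\nu^{2-4m}$.
We are not aware of a published existence theorem at unequal temperatures for longer chains, lattices or general graphs with undamped interior.

\paragraph{Rotors on a graph}
We sort the rotors into layers according to their distance from the baths, and bound one layer at a time, uniformly in the state of the deeper ones.
Once a layer contains several interacting rotors, two obstacles appear.

First, resonances with deeper rotors can convert friction on one rotor of the layer into acceleration of another, so the kinetic energy of the layer need not decrease.
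We replace it by a comparable function that is constant along resonances and is still monotone in the speed of each rotor of the layer.
It is a minimum of maxima. The maxima are of the kind introduced by Graf \cite{Graf} and Yafaev \cite{Yaf} in $N$-body scattering, here applied to Nekhoroshev's resonant subspaces \cite{Nek}.

Second, friction can vanish at leading order.
Suppose that three rotors are attached to a damped one by cosine couplings of strengths $2,3,4$, and that they turn at a common high speed with $2e^{iq_1}+3e^{iq_2}+4e^{iq_3}=0$.
Their forces cancel, and a small change of the couplings does not remove such {\em dark states}.
We therefore compute the drift two orders further, to $\nu^{-4m}$.
In a dark state, all that survives at this order is an It\^o term proportional to the temperatures, and this term is strictly negative.

Unlike \cite{CEP,CE4}, we require the potentials to be trigonometric polynomials. We do not claim that our rates are optimal.

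\medskip\noindent
Section 2 defines the model and proves that it is hypoelliptic and irreducible.
Section 3 describes the limit of the dynamics when one layer becomes infinitely fast.
In section 4 we construct the modified energy of a layer and compute its drift.
Section 5 assembles these energies into a Lyapunov function and proves P1--P3 (Theorem \ref{thm:main}).

\section{Definition and basic results}

Let $\T=\R/2\pi\Z$, $e_k(q)=e^{ik\cdot q}$ and $\jb x=(1+|x|^2)^{1/2}$, and let $\one_v$ denote the standard basis vectors of $\R^n$.
The Poisson bracket is $\{f,g\}=\partial_qf\cdot\partial_pg-\partial_pf\cdot\partial_qg$.
Positive constants $c,C$ may change from line to line.

\begin{defi}
A {\em rotor network} consists of a connected graph $(\cV,\mathcal E)$ with $\cV=\{1,\dots,n\}$, a nonempty proper subset $B\subset\cV$, numbers $\gamma_b,T_b>0$ for $b\in B$, and a Hamiltonian on $\T^n\times\R^n$ of the form
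\[
H=\tfrac12|p|^2+U(q),\qquad U(q)=\sum_{v\in\cV}U_v(q_v)+\sum_{\{u,v\}\in\mathcal E}W_{uv}(q_v-q_u).
\]
Here $U_v$ and $W_{uv}$ are real trigonometric polynomials, each $W_{uv}$ is nonzero with mean zero, and $W_{vu}(s)=W_{uv}(-s)$. We put $W_{uv}=0$ for non-edges.
The dynamics is
\begin{equation}\label{eq:sde}
dq=p\,dt,\qquad dp=-\nabla U(q)\,dt+\sum_{b\in B}\one_b\big(-\gamma_bp_b\,dt+\sqrt{2\gamma_bT_b}\,d\xi_b\big),
\end{equation}
with independent Brownian motions $\xi_b$.
\end{defi}

\noindent
The coefficients are globally Lipschitz, so \eqref{eq:sde} defines a Markov semigroup $P_t$.
Writing $\partial_b=\partial/\partial p_b$, its generator and carr\'e du champ are
\[
L=\{\cdot,H\}+\sum_b\gamma_b(T_b\partial_b^2-p_b\partial_b),\qquad
\Gamma(f,g)=\sum_b\gamma_bT_b\,\partial_bf\,\partial_bg .
\]
With $\Gamma(f)=\Gamma(f,f)$, we have $Le^f=e^f(Lf+\Gamma(f))$.

\begin{defi}\label{def:sep}
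The {\em layer} $\cV_m$ is the set of vertices at distance $m$ from $B$. The {\em depth} $\ell\ge1$ is the largest $m$ with $\cV_m\neq\emptyset$.
\begin{enumerate}
\item The network is {\em separated} if for every $m\ge1$ and every nonempty $S\subseteq\cV_m$ there are adjacent vertices $u\in\cV_{m-1}$ and $v\in S$ such that $W_{uv}$ is not a translate of $W_{uv'}$ for any $v'\in S\setminus\{v\}$.
\item It is {\em strongly separated} if for every such $S$, some $u\in\cV_{m-1}$ has exactly one neighbour in $S$.
\end{enumerate}
We write $p_{[m]}$ and $p_{[\le m]}$ for the momenta in $\cV_m$ and in $\cV_{\le m}=\cV_0\cup\dots\cup\cV_m$, and likewise for angles.
\end{defi}

\begin{rem}
The XY model $W_{uv}=-J_{uv}\cos$ is separated, on any connected graph and for any $B$, if edges with a common vertex have different values of $|J_{uv}|$.
The Cartesian product of a path with any finite graph, with $B$ equal to one or both end faces, is strongly separated whatever the potentials.
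Indeed, take for $u$ the neighbour of $v\in S$ in the direction of a nearest face contained in $B$.
This covers boxes in $\Z^d$ with free or periodic transverse boundary conditions.

Some condition is needed for P1. If two identical leaves are attached to a single damped rotor, then the set where they have equal angles and momenta is invariant. It carries a Gibbs measure of its own, so uniqueness fails.
\end{rem}

\noindent
Telling neighbours apart by inequivalent couplings is an idea of Cuneo and Eckmann \cite{CEc}, who used it for polynomial networks.
For periodic potentials we implement it with the symmetric product of Lewis and Murray \cite{LM}.

\begin{lem}\label{lem:brackets}
Consider a separated network, and let $0\le s\le\ell$.
Let $Y$ be the drift vector field of \eqref{eq:sde}, with $U$ replaced by any smooth potential that has the same derivatives $\partial_{q_u}U$ for all $u$ in the layers $0,\dots,s-1$.
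Let $\cM$ be the smallest $C^\infty$-module of complex vector fields that contains the $\partial_b$ and is closed under Lie brackets and under $[\,\cdot\,,Y]$.
Then $\partial_{q_v},\partial_{p_v}\in\cM$ for all $v\in\cV_{\le s}$.
\end{lem}

\begin{proof}
If $\partial_{p_v}\in\cM$, then its bracket with $Y$ shows that $\partial_{q_v}\in\cM$. This settles $\cV_0$.
Suppose that the claim holds for the layers before $\cV_r$, where $1\le r\le s$, and that $S=\{v\in\cV_r:\partial_{p_v}\notin\cM\}$ is nonempty.
Choose $u,v$ as in Definition \ref{def:sep}(1).
Subtracting known elements of $\cM$ from $[\partial_{q_u},Y]$ gives $\sum_{w\in S}W_{uw}''(q_w-q_u)\partial_{p_w}\in\cM$.
Repeated brackets with $\partial_{q_u}$ separate the harmonics, so
\[
\sum_{w\in S}z_{w,j}\,\partial_{p_w}\in\cM,\qquad z_{w,j}:=\widehat W_{uw}(j)e^{ijq_w},\quad j\ne0 .
\]
For $F=\sum_{w\in S}f_w(q_w)\partial_{p_w}$ and $\tilde F=\sum_{w\in S}\tilde f_w(q_w)\partial_{p_w}$, we have
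\[
[F,[\tilde F,Y]]=-\sum_{w\in S}(f_w\tilde f_w)'\,\partial_{p_w}.
\]
Hence $\sum_wz_{w,j_1}\cdots z_{w,j_d}\partial_{p_w}\in\cM$ whenever the weight $j_1+\dots+j_d$ is positive: put the positive indices first, so that no partial sum vanishes.

As $q_w$ varies, $z_w=(z_{w,j})_j$ traces an orbit of the circle group, and the orbit of $z_v$ is disjoint from the others.
Since $z_{w,-j}=\overline{z_{w,j}}$, the Stone--Weierstrass theorem and averaging over the circle show that polynomials of weight zero separate distinct orbits.
So there is such a polynomial $\Pi_0$ with $\Pi_0(z_v)=1$ and $\Pi_0(z_w)=0$ for $w\in S\setminus\{v\}$.
Take $j>0$ with $\widehat W_{uv}(j)\neq0$. Then $z_{v,j}\partial_{p_v}=\sum_wz_{w,j}\Pi_0(z_w)\partial_{p_w}\in\cM$, which contradicts $v\in S$.
\end{proof}

\noindent
Irreducibility now follows by comparison with equilibrium, as in Hairer's note \cite{Hai}.

\begin{prop}\label{prop:irr}
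For a separated network, $P_t$ is strong Feller for $t>0$, and invariant probability measures have smooth densities.
For every $x$ and every Borel set $O$ of positive Lebesgue measure, there is an integer $j\ge1$ with $P_j(x,O)>0$.
\end{prop}

\begin{proof}
Lemma \ref{lem:brackets} with $s=\ell$ is the parabolic H\"ormander condition, which gives the first assertions \cite{Hor}.
For the last one, replace $(\gamma_b,T_b)$ by $(\gamma_bT_b,1)$. By Girsanov's theorem this does not change the null sets of $P_j(x,\cdot)$, and now the probability measure $\mu_0\propto e^{-H}dq\,dp$ is invariant.
The set $A=\{x:P_j(x,O)=0\text{ for all }j\ge1\}$ satisfies $P_11_A\ge1_A$, with equality $\mu_0$-almost everywhere by invariance.
The continuous function $P_11_A$ therefore takes only the values $0$ and $1$, and is constant.
If $A$ were nonempty, we would get $\mu_0(A)=1$, and hence $\mu_0(O)=\int P_1(x,O)\,d\mu_0=0$.
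\end{proof}

\section{Time evolution at high momentum}

From now on the network is separated. In this section and the next we fix $m\in\{1,\dots,\ell\}$.
Vertices of $\cV_{\le m-1}$, and vectors supported on them, are called {\em outer}, and we write
\[
q'=q_{[\le m-1]},\qquad p'=p_{[\le m-1]},\qquad \nu=|p_{[m]}| .
\]
No bound is ever assumed on the momenta in deeper layers.

\begin{defi}
A {\em cone} is a subset $\{\nu>\nu_0,\ |p'|<\delta_0\nu\}$ of phase space, with $\nu_0\ge1$ and $0<\delta_0\le1$.
The class $S^j$ consists of the smooth functions $f$ on a cone that satisfy $|\partial_q^\sigma\partial_p^\tau f|\le C_{\sigma\tau}\nu^{j-|\tau|}$ for all multi-indices $\sigma,\tau$.
The finite sums $\sum_kf_k(p)e_k(q)$ in $S^j$ form the class $\cP^j$, and
\[
\cQ^j:=\cP^j+\sum_{b\in B}p_b\cP^j\subseteq\cP^{j+1}.
\]
A {\em cutoff} for a cone is a smooth function $\zeta(p)\in[0,1]$ with the bounds of $S^0$, supported in that cone and equal to $1$ on a smaller cone.
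\end{defi}

\noindent
We shall pass to a smaller cone finitely many times without comment.
Note that $S^iS^j\subseteq S^{i+j}$ and $\{S^i,S^j\}\subseteq S^{i+j-1}$.

Call a sequence $x_N=(q_N,p_N)$ {\em escaping} if $\nu_N\to\infty$, the $p'_N$ are bounded, $q_N$ converges to some $q^*$, and $k\cdot p_N$ converges in $[-\infty,\infty]$ for each $k\in\Z^n$.
The vectors $k$ for which the limit is finite form a subgroup $\Lambda\subseteq\Z^n$, which contains all outer integer vectors.
For $f\in\cP^j$ we put
\[
f^\infty(q):=\lim_{N\to\infty}\nu_N^{-j}f(q,p_N),
\]
and for $f=f_0+\sum p_bf_b\in\cQ^j$, with a fixed decomposition, we put $f^\infty=f_0^\infty+\sum p_bf_b^\infty$.
Only finitely many symbols will be used, so we may assume that their limits exist by passing to a subsequence.
For a trigonometric polynomial $f$ and a coset $\mathfrak c\in\Z^n/\Lambda$, let $f_{\mathfrak c}=\sum_{k\in\mathfrak c}f_ke_k$.

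Over bounded times, a Fourier mode of the potential has no effect in the limit $|k\cdot p|\to\infty$.
For the Hamiltonian flow on $T^*\T^n$, this is shown by van Nuland and Stienstra in \cite[section 3.2]{NS}.
We need the following version with noise.

\begin{lem}\label{lem:limit}
For each escaping sequence, there is a probability measure $\pi$ on phase space with the following properties.
\begin{enumerate}
\item For $f\in\cQ^0$ and any cutoff $\zeta$ for its cone, $\int_0^1P_t(\zeta f)(x_N)\,dt\to\int f^\infty d\pi$.
\item If $k\notin\Lambda$, then $\int e_k\,d\pi=\int p_be_k\,d\pi=0$.
\item Let $\cI$ be the ideal of trigonometric polynomials that vanish $\pi$-almost everywhere, and let $f\in\cI$.
Then $f_{\mathfrak c}\in\cI$ for all cosets $\mathfrak c$, and $\partial_{q_u}f\in\cI$ for all outer $u$.
Moreover, $f$ vanishes identically in $q'$ when the other angles are those of $q^*$.
\end{enumerate}
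\end{lem}

\begin{proof}
Let $w_N$ be the projection of $p_N$ onto $\Lambda^\perp$. Then $p_N-w_N$ converges to some $p^*$, the outer components of $w_N$ vanish, and $|k\cdot w_N|\to\infty$ for $k\notin\Lambda$.
Solve \eqref{eq:sde} from each $x_N$ with the same Brownian path.
The pair $(\tilde q,\tilde p)=(q-tw_N,p-w_N)$ solves \eqref{eq:sde} with force $-\nabla U(\tilde q+tw_N)$, and $|\tilde p|\le C(1+\sup_{[0,1]}|\xi|)$ on $[0,1]$.
An integration by parts shows that $\int_0^te_k(\tilde q(s)+sw_N)\,ds\to0$, uniformly in $t\le1$, for $k\notin\Lambda$.
By Gronwall's inequality, $(\tilde q,\tilde p)$ converges uniformly to the solution $(\bar q,\bar p)$ from $(q^*,p^*)$ for the potential $U_\Lambda$ that retains only the modes of $U$ in $\Lambda$.

Let $\pi$ be the law of $(\bar q(t)+s,\bar p(t))$, where $t$ and $s$ are independent of each other and of $\xi$, and uniform on $[0,1]$ and on the group $\T_\Lambda=\{s:e_k(s)=1\text{ for all }k\in\Lambda\}$.
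Invariance under $\T_\Lambda$ gives (2) and the first assertion of (3).
The coefficients of a symbol in $\cP^0$ change by $O(1/\nu_N)$ along each path, so (1) follows from the Riemann--Lebesgue lemma and dominated convergence.

Finally, let $\mathcal J$ be the ideal of smooth functions that almost surely vanish at $(\bar q(t),\bar p(t))$ for all $t\in[0,1]$.
For $g\in\mathcal J$, both the martingale and the drift in It\^o's formula vanish. Thus $\mathcal J$ is stable under the $\partial_b$, and then also under the drift field $Y$ of the limit equation.
It is therefore stable under the module $\cM$ of Lemma \ref{lem:brackets}, which applies to $U_\Lambda$ with $s=m-1$.
Now $f\in\cI$ if and only if all translates of $f$ by $\T_\Lambda$ lie in $\mathcal J$. So $\cI$ is stable under outer derivatives.
In particular, all outer derivatives of $f$ vanish at $q^*$, and the last assertion follows by analyticity.
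\end{proof}

\section{The energy of a layer}

We first define the modified energy $G$ as a function of the momenta (subsection \ref{ss:G}).
We then correct it for the Hamiltonian motion (\ref{ss:nf}) and for the baths (\ref{ss:drift}), and determine the sign of the remaining drift in dark states (\ref{ss:dark}).

Every polynomial symbol below is obtained from $U$ by sums, derivatives, Fourier multipliers, and a number of products that is bounded in terms of $m$.
We may therefore fix in advance a radius $K\ge1$ such that $\cK=\{k\in\Z^n:|k|\le K\}$ contains all frequencies that occur, together with their differences.

\subsection{Definition of the modified energy}\label{ss:G}

\begin{lem}\label{lem:G}
There are $\delta>0$ and a smooth function $G(p)$ on $\{\nu>0\}$ such that:
\begin{enumerate}
\item $G\ge c\nu^2$, and $|\partial^\tau G|\le C_\tau\nu^{2-|\tau|}$ for all $\tau$;
\item if $k\in\cK$ and $|k\cdot p|\le\delta\nu$, then $k\cdot\nabla G=0$;
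\item if $v\in\cV_m$, then $p_v\partial_{p_v}G\ge0$, and $p_v\partial_{p_v}G\ge c\nu^2$ whenever $|p_v|\ge\nu/n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0<\sigma\le1$ and a finite nonzero family $t=(t_i)$ of nonnegative numbers, let $\max_\sigma(t)$ be the expectation of $\max_i\theta_it_i$, where the $\theta_i$ are independent with a smooth density supported in $[1,1+\sigma]$.
This function is smooth and homogeneous of degree one, and its partial derivatives are nonnegative with sum in $[1,2]$.
Locally it depends only on the {\em leading} indices, those with $(1+\sigma)t_i\ge\max t$.

Let $E$ and $M$ range over the subspaces spanned by subsets of $\cK$, with $E\subseteq M$ and $M\supseteq\R^{\cV_m}$. Write $p_E,p_M$ for the orthogonal projections of $p$.
Let $d_0$ be the least nonzero distance from a point of $\cK$ to a subspace spanned by a subset of $\cK$.
Choose $A\ge4$ with $d_0\sqrt{A/4-1}\ge K+1$, then a small $\varepsilon>0$, and put $\varepsilon_r=\varepsilon^{n+1-r}$. Define
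\[
\psi_M={\max}_{\varepsilon_0}\big((1+\varepsilon_{\dim E})|p_M-p_E|^2\big)_{E},\qquad
G=1\big/{\max}_1\big(A^{\dim M}/\psi_M\big)_M .
\]
Since $|p_M|^2\le\psi_M\le2|p_M|^2$, a leading $M$ satisfies
\[
|p_M|^2\le4A^{\dim M-\dim M'}|p_{M'}|^2\quad\text{for all }M'.
\]
Taking $M'=\R^{\cV_m}$ gives $\nu\le|p_M|\le2A^{n/2}\nu$. As $\psi_M$ is a smooth homogeneous function of $p_M\neq0$, this proves (1).
Taking $M'=M+\R k$ with $k\in\cK\setminus M$ gives
\begin{equation}\label{eq:outM}
|k\cdot p|\ge d_0|p_{M'}-p_M|-K|p_M|\ge\nu .
\end{equation}
Next, let $E$ be leading in $\psi_M$, with $\dim E=r$. Then $(1+\varepsilon_r)^2|p_M-p_E|^2$ is at least as large as every entry in the definition of $\psi_M$.
Comparing with the entries for $\{0\}$ and for $E'=E+\R k$, where $k\in\cK\cap M\setminus E$, we find for small $\varepsilon$ that
\[
|p_E|^2\le2\varepsilon_r|p_M|^2,\qquad |p_{E'}-p_E|^2\ge\tfrac14\varepsilon_{r+1}|p_M|^2 .
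\]
Consequently, again for small $\varepsilon$,
\begin{equation}\label{eq:inM}
|k\cdot(p_M-p_E)|\ge\tfrac12d_0\sqrt{\varepsilon_{r+1}}\,|p_M|\ge2|k\cdot p_E| .
\end{equation}
So the ratio of $k\cdot p$ to $k\cdot(p_M-p_E)$ lies in $[\frac12,\frac32]$.

Now $\nabla G=\sum\lambda_{M,E}(p_M-p_E)$, summed over leading pairs, with $\lambda_{M,E}\ge0$ and $\sum\lambda_{M,E}\ge c$.
Choose $\delta<\min(1,d_0\sqrt{\varepsilon_1}/4)$. By \eqref{eq:outM} and \eqref{eq:inM}, a vector $k$ as in (2) lies in $E$ for every leading pair, which proves (2).
For (3), note that $\one_v\in M$.
If $\one_v\notin E$, then $p_v(p_M-p_E)_v\ge\frac23p_v^2$.
If $\one_v\in E$, the pair contributes zero, and $|p_v|\le|p_E|<\nu/n$ for small $\varepsilon$.
\end{proof}

\subsection{The normal form}\label{ss:nf}

Put $\delta_1=\delta/(100m)$, and work in cones with $\delta_0\le\delta_1/(4K)$.
Fix an even smooth function $\rho$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. We write
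\[
\alpha_k=k\cdot p,\qquad\beta_k=k\cdot\nabla G,\qquad X_0=p\cdot\partial_q,\qquad X=\nabla G\cdot\partial_q=\{\cdot,G\}.
\]
By Lemma \ref{lem:G}(2), $G$ does not depend on $p'$ in these cones.
Call $f\in\cP^j$ {\em slow} if each $f_k$ is supported where $|\alpha_k|\le\delta_1\nu$, and {\em fast} if each $f_k$ is supported where $|\alpha_k|\ge\delta\nu/8$.
Then $X$ annihilates slow symbols, and its image consists of fast ones.
On symbols supported where $|\alpha_k|\ge c\nu$, division of $f_k$ by $i\alpha_k$ defines $X_0^{-1}$, which lowers the order by one.

The transmission of a vibration from $v\in\cV_m$ to the baths is described by the matrices $\cA_r=(-W''_{uw}(q_w-q_u))_{u\in\cV_{r-1},w\in\cV_r}$ and the vectors
\[
A^{v,j}(q')=\cA_1\cdots\cA_{m-1}\big(-ij\,\widehat W_{uv}(j)e^{-ijq_u}\big)_{u\in\cV_{m-1}},\qquad j\neq0,
\]
whose components are indexed by $B$.

\begin{lem}\label{lem:nf}
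There is a canonical transformation $\Phi$ such that $f\circ\Phi^{\pm1}-f\in S^{j-2}$ for all $f\in S^j$, and such that, modulo $S^{-4m-4}$,
\[
H\circ\Phi=\tfrac12|p|^2+Z,\qquad q_b\circ\Phi=q_b+\tilde y_b,\qquad p_b\circ\Phi=p_b+\tilde\eta_b .
\]
Here $Z\in\cP^0$ is slow, $\tilde y_b\in y_b+\cP^{-2m-2}$ and $\tilde\eta_b\in\eta_b+\cP^{-2m-1}$, and the real symbols $y_b\in\cP^{-2m}$ and $\eta_b\in\cP^{1-2m}$ have the following properties.
\begin{enumerate}
\item Their frequencies have the form $k=k'+j\one_v$, with $k'$ outer, $v\in\cV_m$ and $j\neq0$.
\item Where $|\alpha_k|\ge\delta\nu/2$, we have $\eta_{b,k}=i\alpha_ky_{b,k}$, and $y_{b,k}$ is a linear combination of products $(\alpha_{k_1}\cdots\alpha_{k_m})^{-2}$ in which each $k_r-k$ is outer. The coefficients of this combination are constants, and their sum is the $k'$-th Fourier coefficient of $A_b^{v,j}$.
\end{enumerate}
\end{lem}

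\begin{proof}
Let $\Phi$ be the time-one Hamiltonian flow of $\chi=\chi_1+\dots+\chi_{2m+2}$, with $\chi_r\in\cP^{1-2r}$.
This flow moves $q$ by $S^{-2}$ and $p$ by $S^{-1}$, so it is defined on a smaller cone and preserves the classes $S^j$.
The operator $\{\cdot,\chi\}$ lowers the order by two.
By Taylor's formula, the term of order $2-2r$ in $H\circ\Phi-\frac12|p|^2$ is $R_r-X_0\chi_r$. Here $R_1=U$, and for $r\ge2$,
\[
R_r=\{U,\chi_{r-1}\}+R_r',
\]
where $R'_r$ is a combination of iterated brackets of the $\chi_s$ and $X_0\chi_s$ with $s\le r-1$, and of the $\{U,\chi_s\}$ with $s\le r-2$.
Let $\Pi$ multiply the $k$-th coefficient by $\rho(\alpha_k/\delta_1\nu)$, and put
\[
\chi_r=X_0^{-1}(1-\Pi)R_r,\qquad Z=\sum_r\Pi R_r .
\]
The remainder then lies in $S^{-4m-4}$.

Since $1-\Pi$ kills outer frequencies, $\chi_1$ depends only on the variables of the layers $\ge m-1$.
A bracket with $U$ adds at most one layer, so $\chi_r$ depends only on the layers $\ge m-r$.
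The Taylor expansions of $q_b\circ\Phi$ and $p_b\circ\Phi$ therefore have the stated form, with $y_b=\partial_b\chi_m$ and $\eta_b=-\partial_{q_b}\chi_m$.

For $r\le m$, put $y^{(r)}=\partial_{p_{[m-r]}}\chi_r$ and $F^{(r)}=\partial_{q_{[m-r]}}R_r$.
Neither $R_r'$ nor $\chi_{r-1}$ depends on layer $m-r$. Hence $R_r$ is independent of $p_{[m-r]}$, and
\[
F^{(1)}=\partial_{q_{[m-1]}}U,\qquad F^{(r)}=\cA_{m-r+1}\,y^{(r-1)} .
\]
Thus $y^{(r)}$ and $\partial_{q_{[m-r]}}\chi_r$ contain only non-outer frequencies of $F^{(r)}$, which proves (1).
Where $|\alpha_k|>\delta_1\nu$, differentiation of $\chi_{r,k}=R_{r,k}/(i\alpha_k)$ gives $y^{(r)}_k=\alpha_k^{-2}F_k^{(r)}$, and $\eta_k=i\alpha_k^{-1}F_k^{(m)}$.
Outer shifts within $\cK$ change $\alpha_k$ by at most $\delta_1\nu/4$, so (2) follows by induction.
\end{proof}

\noindent
For $k=k'+j\one_v$ as in (1), we have $\beta_k=j\partial_{p_v}G$. Lemma \ref{lem:G} therefore gives
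\begin{equation}\label{eq:sign}
\alpha_k\beta_k\ge0,\qquad \theta_0|\beta_k|\le\tfrac12|\alpha_k|,
\end{equation}
for a constant $\theta_0>0$.

\subsection{The effect of the heat baths}\label{ss:drift}

We now remove the oscillating terms produced by the baths, using corrections in the manner of \cite{HM,CEP}. Let
\[
L_0=X_0+L',\qquad L'=\{\cdot,Z\}+\sum_b\gamma_b(T_b\partial_b^2-p_b\partial_b).
\]
Since $XZ=0$ and $\partial_bG=0$, we have $L_0G=0$, and $L_0$ commutes with $X$.

\begin{lem}\label{lem:fast}
If $f\in\cP^j$ is fast, then there is $g\in X_0^{-1}f+\cP^{j-2}$ with $L_0g-f\in S^{j-4m-3}$.
\end{lem}

\begin{proof}
Take $g=\sum_{r=0}^{4m+2}X_0^{-1}(-L'X_0^{-1})^rf$.
This is well defined, because $L'$ preserves each $\cP^j$ and shifts the values of $\alpha_k$ on the supports by at most $\delta_1\nu$, while $(4m+3)\delta_1<\delta/8$.
\end{proof}

\noindent
Put $a_b=Xy_b\in\cP^{1-2m}$, and $|a|^2=\sum_ba_b^2$.

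\begin{prop}\label{prop:drift}
On some cone there are a smooth function $\hG=G+O(1)$, a symbol $h\in\cQ^{-4m}$ and a constant $c_0>0$ such that
\begin{gather*}
L\hG\le-2c_0|a|^2+h+C\jb{p'}^2\nu^{-4m-1},\\
\Gamma(\hG)\le C|a|^2+C\nu^{-4m},\qquad |L\hG|\le C\nu^{2-4m}.
\end{gather*}
The symbol $h$ is the sum of $\sum_b\gamma_bT_b\{y_b,a_b\}$ and finitely many products of the forms
\begin{equation}\label{eq:null}
\eta_b\,XF,\qquad a_bF,\qquad (X_0^{-1}a_b)F,\qquad(\partial g_2)F .
\end{equation}
Here $\partial g_2$ is a first partial derivative of the symbol \eqref{eq:g2} below, and $F\in\cQ^j$, where $j$ makes the total order equal to $-4m$.
\end{prop}

\begin{proof}
Write $\equiv$ for equality up to products \eqref{eq:null} and errors $O(\jb{p'}^2\nu^{-4m-1})$.
Define $\tilde Lf=(L(f\circ\Phi^{-1}))\circ\Phi$ and $D_b=\partial_b+\{\tilde y_b,\cdot\}$.
As $\partial_b=\{q_b,\cdot\}$, Lemma \ref{lem:nf} gives, for $f\in S^2$ and modulo $S^{-4m-2}$,
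\begin{equation}\label{eq:Lt}
\tilde Lf=L_0f+\sum_b\gamma_b\big(T_b(D_b^2-\partial_b^2)f-p_b\{\tilde y_b,f\}-\tilde\eta_bD_bf\big).
\end{equation}
In particular $\tilde Lf\equiv L_0f$ for $f\in S^{1-4m}$.

We start with the terms that are linear in $\tilde y$. Since $D_bG=X\tilde y_b$,
\[
\tilde LG\equiv-Xf_1+\sum_b\gamma_b\big(T_b\{y_b,a_b\}-\tilde\eta_bX\tilde y_b\big),\qquad f_1=\sum_b\gamma_b(p_b\tilde y_b-T_b\partial_b\tilde y_b).
\]
Multiplying the coefficients of $f_1$ by $1-\rho(\alpha_k/\delta\nu)$ makes it fast without changing $Xf_1$.
Apply Lemma \ref{lem:fast} to this symbol, and let $g_1$ be the image of the solution under $X$. Then $L_0g_1\equiv Xf_1$, and
\[
g_1\in\sum_b\gamma_bp_bX_0^{-1}a_b+X\cP^{-2m-1}.
\]
It follows that
\begin{align*}
\partial_bg_1&\in\gamma_bX_0^{-1}a_b+X\cQ^{-2m-2},\\
\{\tilde y_b,g_1\}&\in\sum_{b'}\gamma_{b'}(\partial_{q_{b'}}y_b)X_0^{-1}a_{b'}+\cQ^{-4m-1}.
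\end{align*}
These lie in $S^{-2m}$ and $S^{-4m}$ respectively, so $(D_b^2-\partial_b^2)g_1$ and $\tilde\eta_b\{\tilde y_b,g_1\}$ lie in $S^{-4m-1}$. Substitution in \eqref{eq:Lt} yields
\begin{equation}\label{eq:step1}
\tilde L(G+g_1)\equiv\sum_b\gamma_b\big(T_b\{y_b,a_b\}-\eta_b(a_b+\gamma_bX_0^{-1}a_b)\big).
\end{equation}

Next we turn the last product into a nonnegative term.
Put $\sigma_k=\alpha_k-\theta_0\beta_k$ and $d_{kl}=(\alpha_k-\alpha_l)/\nu$, where $k,l$ range over the frequencies of the $y_b$ and $\eta_b$.
If $|d_{kl}|\le\delta/4$, then $\beta_k=\beta_l$ by Lemma \ref{lem:G}(2).
If in addition $\beta_l\ne0$, then $|\alpha_k|\ge3\delta\nu/4$, $|\sigma_l|\ge\delta\nu/2$ and $\sigma_k=\sigma_l+\nu d_{kl}$.
Up to a fast symbol, $\eta_b(a_b+\gamma_bX_0^{-1}a_b)-\theta_0a_b^2$ therefore equals
\[
\sum_{k,l}\rho(4d_{kl}/\delta)\,\beta_l\Big(\sigma_k+i\gamma_b+i\gamma_b\frac{\alpha_k-\alpha_l}{\alpha_l}\Big)y_{b,k}\overline{y_{b,l}}\,e_{k-l}.
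\]
The middle term contributes zero, as the substitution $(k,l)\mapsto(-l,-k)$ shows.
Choose a smooth, even, positive definite function $\rho_+$ supported in $[-\delta/4,\delta/4]$, with $\rho_+(0)=1$. Then
\[
\phi(d,s)=d^{-1}\big(\rho(4d/\delta)(s+d)-\rho_+(d)\,s\sqrt{1+d/s}\big)
\]
is smooth for $|s|>\delta/4$, so we may define the real symbol
\begin{equation}\label{eq:g2}
g_2=\sum_b\gamma_b\sum_{k,l}\beta_l\Big(-i\phi(d_{kl},\sigma_l/\nu)+\frac{\gamma_b\,\rho(4d_{kl}/\delta)}{\alpha_l}\Big)y_{b,k}\overline{y_{b,l}}\,e_{k-l}\in\cP^{1-4m}.
\end{equation}
By construction,
\[
\sum_b\gamma_b\eta_b(a_b+\gamma_bX_0^{-1}a_b)=\theta_0\sum_b\gamma_ba_b^2+Q+X_0g_2+f_3,
\]
where $f_3\in\cP^{2-4m}$ is fast and, by \eqref{eq:sign},
\[
Q=\sum_b\gamma_b\sum_{k,l}\rho_+(d_{kl})\sqrt{\beta_k\sigma_k}\sqrt{\beta_l\sigma_l}\;y_{b,k}\overline{y_{b,l}}\,e_{k-l}
\]
satisfies $0\le Q\le C\nu^{2-4m}$.
We have $L'g_2\equiv0$, and Lemma \ref{lem:fast} provides $g_3\in\cP^{1-4m}$ with $L_0g_3\equiv f_3$.
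With $\tilde G=G+g_1+g_2+g_3$, equation \eqref{eq:step1} becomes
\[
\tilde L\tilde G\equiv-\theta_0\sum_b\gamma_ba_b^2-Q+\sum_b\gamma_bT_b\{y_b,a_b\}.
\]
Moreover, $D_b\tilde G=a_b+O(\nu^{-2m})$.
Set $\hG=\tilde G\circ\Phi^{-1}$. The assertions follow, because composition with $\Phi^{-1}$ changes $a_b$ by $O(\nu^{-2m-1})$ and $h$ by $O(\nu^{-4m-1})$.
\end{proof}

\subsection{Dark states}\label{ss:dark}

Call an escaping sequence {\em dark} if $a_b^\infty\in\cI$ for all $b\in B$.
Along such a sequence the friction term $|a|^2$ vanishes at leading order, and the sign of the drift is decided by $h$.

The reason for the next result can be seen in a simpler situation.
A rotor driven by a random force with spectral density $D$ diffuses in momentum with a drift proportional to $D'(p)$.
After $m$ layers we have $D(p)\sim p^{-4m}$, so this drift points towards zero.
When several rotors are in a dark configuration, their random forces cancel, but their drifts add up.

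\begin{prop}\label{prop:dark}
\leavevmode
\begin{enumerate}
\item Along a dark sequence, $\int h^\infty d\pi<0$.
\item A strongly separated network has no dark sequences.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a dark sequence, and let $k,l$ denote frequencies as in Lemma \ref{lem:nf}(1).
If $k-l\in\Lambda$, then $\beta_k=\beta_l$ near $p_N$ for large $N$.
So $\alpha_k^\infty$, $\beta_k^\infty$ and $(\nabla\beta_k)^\infty$ depend only on the coset $\mathfrak c$ of $k$; we write $\alpha_{\mathfrak c}$ and $\beta_{\mathfrak c}$ for the first two.
Call $\mathfrak c$ {\em active} if $\beta_{\mathfrak c}\ne0$. In that case $|\alpha_{\mathfrak c}|\ge\delta$ and $\beta_{\mathfrak c}/\alpha_{\mathfrak c}>0$.
Put $Y_{b,\mathfrak c}=(y_b^\infty)_{\mathfrak c}$. We claim that
\begin{equation}\label{eq:alt}
Y_{b,\mathfrak c}\in\cI\ \text{ if $\mathfrak c$ is active},\qquad (\nabla\beta_k)^\infty=0\ \text{ if the coset of $k$ is not}.
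\end{equation}
The first part follows from $a_b^\infty=\sum i\beta_{\mathfrak c}Y_{b,\mathfrak c}$ and Lemma \ref{lem:limit}(3).
For the second, note that on a ball of radius $c\nu_N$ about $p_N$, the function $\beta_k$ does not change sign: it vanishes there if $\alpha_k^\infty=0$, and otherwise \eqref{eq:sign} applies.
Its second derivatives are $O(1/\nu_N)$, and its value at $p_N$ is $o(\nu_N)$. By Taylor's formula, its gradient at $p_N$ is $o(1)$.

\medskip\noindent{\bf(1)}
We first show that the products \eqref{eq:null} contribute nothing.
By \eqref{eq:alt} and Lemma \ref{lem:nf}(2), the limits of $a_b$, $X_0^{-1}a_b$ and $X\eta_b$ lie in $\cI$.
By Lemma \ref{lem:limit}(2), the limit of any of our symbols in the image of $X$ has integral zero.
Since $\eta_bXF=X(\eta_bF)-(X\eta_b)F$, this disposes of the first three products.

For the fourth we show that $(\partial g_2)^\infty\in\cI$. Only the term with $\phi$ in \eqref{eq:g2} is of leading order.
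By \eqref{eq:alt}, and because $\beta_k=\beta_l$ near the support of $\phi$, only pairs of active cosets contribute.
A single derivative of $\beta_l\phi\,y_{b,k}\overline{y_{b,l}}e_{k-l}$ splits into terms of the following kind: in the limit, either $k$ enters only through its coset and the factor $y_{b,k}^\infty e_k$, or $l$ enters only through its coset and the factor $\overline{y^\infty_{b,l}e_l}$.
Summing that index over its coset produces a factor $Y_{b,\mathfrak c}$ or $\overline{Y_{b,\mathfrak c}}$, which lies in $\cI$.

It remains to consider
\[
\{y_b,a_b\}=X(\partial_qy_b\cdot\partial_py_b)+\nabla^2G(\partial_qy_b,\partial_qy_b)-2\,\partial_py_b\cdot\partial_qa_b .
\]
In the limit, the first term has integral zero.
For $k,l$ in a common coset, $k\cdot(\nabla^2G)^\infty l$ depends only on that coset, and it vanishes if the coset is not active.
So the integral of the second term is a combination of the $\int|Y_{b,\mathfrak c}|^2d\pi$ with $\mathfrak c$ active, which are zero.
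In the third term, $\partial_{q_v}a_b^\infty$ lies in $\cI$ for outer $v$ by Lemma \ref{lem:limit}(3), and it is zero for $v$ beyond $\cV_m$.
For $v\in\cV_m$ and active $\mathfrak c$, Lemma \ref{lem:nf}(2) gives
\[
(\partial_{p_v}y_b)^\infty_{\mathfrak c}=\frac{2mi}{\alpha_{\mathfrak c}}\,\partial_{q_v}Y_{b,\mathfrak c},\qquad(\partial_{q_v}a_b)^\infty_{\mathfrak c}=i\beta_{\mathfrak c}\,\partial_{q_v}Y_{b,\mathfrak c}.
\]
Different cosets are orthogonal in $L^2(\pi)$, so we arrive at
\begin{equation}\label{eq:ito}
\int h^\infty d\pi=-4m\sum_b\gamma_bT_b\sum_{\mathfrak c\text{ active}}\frac{\beta_{\mathfrak c}}{\alpha_{\mathfrak c}}\sum_{v\in\cV_m}\int|\partial_{q_v}Y_{b,\mathfrak c}|^2\,d\pi .
\end{equation}

To see that this is nonzero, choose $v\in\cV_m$ with $|\alpha^\infty_{\one_v}|\ge n^{-1/2}$.
Choose a path $b=v_0,v_1,\dots,v_m=v$ with $v_r\in\cV_r$, and integers $j_r$ of alternating sign with $\widehat W_{v_{r-1}v_r}(j_r)\neq0$. Put $j=j_m$.
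These choices contribute to $A_b^{v,j}$ a monomial whose exponents at $v_0,\dots,v_{m-1}$ are $-j_1,j_1-j_2,\dots,j_{m-1}-j_m$.
All of these are nonzero, so the monomial determines the path and the $j_r$, and it cannot cancel. Hence $A_b^{v,j}\ne0$.

By Lemma \ref{lem:G}(3), the coset $\mathfrak c$ of $j\one_v$ is active, and it contains no other multiple of $\one_v$. Therefore
\[
\partial_{q_v}Y_{b,\mathfrak c}=ij\,\alpha_{\mathfrak c}^{-2m}A_b^{v,j}(q')\,e^{ijq_v}.
\]
By the last assertion of Lemma \ref{lem:limit}, this is not in $\cI$. So \eqref{eq:ito} is negative.

\medskip\noindent{\bf(2)}
The set $S=\{v\in\cV_m:\beta^\infty_{\one_v}\ne0\}$ is nonempty by Lemma \ref{lem:G}(3).
With the angles in $\cV_m$ fixed at their values in $q^*$, Lemma \ref{lem:nf}(2) gives $a^\infty=\cA_1\cdots\cA_{m-1}F$, where
\[
F_u=\sum_{v\in S}\sum_{j\ne0}j^2\beta_{\one_v}^\infty\,(j\alpha_{\one_v}^\infty)^{-2m}\,\widehat W_{uv}(j)\,e^{ij(q_v^*-q_u)},\qquad u\in\cV_{m-1}.
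\]
If $u$ has exactly one neighbour in $S$, then $F_u\neq0$.
Strong separation, applied to the support of a vector, likewise shows that each $\cA_r$ is injective on vectors of trigonometric polynomials.
So $a^\infty$ does not vanish identically in $q'$, which contradicts Lemma \ref{lem:limit}(3).
\end{proof}

\section{Convergence to the steady state}

For $0\le m\le\ell$, let $\kappa_m=2m-1$ if the network is strongly separated, and $\kappa_m=2m$ otherwise.
We first turn Proposition \ref{prop:dark} into a uniform estimate.

\begin{lem}\label{lem:avg}
Let $m\ge1$ and $\kappa=\kappa_m$. There are smooth functions $f_\lambda$ on phase space, nonincreasing in $\lambda\ge1$, with the following properties.
\begin{enumerate}
\item $f_\lambda\le C\jb{p'}$ uniformly in $\lambda$, and for fixed $\lambda$, the function $f_\lambda$ and each of its derivatives are $O(\jb{p'})$.
\item For all small $\theta>0$, we have on a cone depending on $\lambda$ that
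\[
L\hG+\theta\Gamma(\hG)\le\hG^{-\kappa}\big(f_\lambda+C\theta+C_\lambda\jb{p'}^2/\nu\big).
\]
\item For each $R$ there are $\lambda$ and $c>0$ such that $\bar f_\lambda:=\int_0^1P_tf_\lambda\,dt\le-c$ whenever $|p'|\le R$ and $\nu$ is large enough.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta$ be a cutoff for the cone of Proposition \ref{prop:drift}.
Put $f_\lambda=\zeta G^{2m}(h-\lambda\nu^{-2}|a|^2)$ if $\kappa=2m$, and $f_\lambda=-c_0\zeta G^{2m-1}|a|^2$ if $\kappa=2m-1$.
Then (1) is clear, and (2) follows from that proposition once $c_0\nu^2\ge\lambda$.

If (3) fails, there is an escaping sequence $(x_N)$ with $\liminf\bar f_{\lambda_N}(x_N)\ge0$ for some $\lambda_N\to\infty$.
Note that $G^\infty$ is a positive constant.
In both cases, Lemma \ref{lem:limit}(1) gives $\int|a^\infty|^2d\pi=0$, so the sequence is dark.
If $\kappa=2m$, it also gives $\int h^\infty d\pi\ge0$. This contradicts Proposition \ref{prop:dark}.
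\end{proof}

\noindent
We can now work our way inwards from the baths. As in \cite{CEP,CE4}, functions defined in different regions are joined by adding their exponentials.

\begin{prop}\label{prop:V}
For each $0\le m\le\ell$ there is a smooth function $V_m$ on phase space such that, with $r_m=\jb{p_{[\le m]}}$,
\[
c\,r_m^2\le\log V_m\le Cr_m^2,\qquad\Gamma(\log V_m)\le Cr_m^{C},\qquad LV_m\le C-c\,r_m^{-2\kappa_m}V_m .
\]
\end{prop}

\begin{proof}
Since $\nabla U$ is bounded, $V_0=\exp(r_0^2/(4\max T_b))$ satisfies $LV_0\le C-cr_0^2V_0$.

Let $m\ge1$, and suppose that $V_{m-1}$ has been constructed. Put $\Theta=\log V_{m-1}$ and $\kappa=\kappa_m=\kappa_{m-1}+2$.
Then $L\Theta+\Gamma(\Theta)\le Ce^{-\Theta}-c\Theta^{2-\kappa}$, so the chain rule gives
\begin{equation}\label{eq:W}
L\Theta^\kappa+\tfrac12\Theta^{\kappa-1}\Gamma(\Theta)\le C_1-2c_1\jb{p'}^2 .
\end{equation}
Choose $R$ with $c_1R^2\ge C_1$, take $c$ from Lemma \ref{lem:avg}(3), and put $\epsilon=c/(2C_1)$.
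We have $\bar f_\lambda\le C\jb{p'}$ uniformly in $\lambda$, so there is $R'\ge R$ with $\bar f_\lambda\le\frac12\epsilon c_1\jb{p'}^2$ for $|p'|\ge R'$.
Fix $\lambda$ large enough for Lemma \ref{lem:avg}(3) to apply to both $R$ and $R'$.
Considering the three ranges of $|p'|$, we find $c_2>0$ such that, for large $\nu$,
\begin{equation}\label{eq:neg}
\bar f_\lambda+\epsilon\big(C_1-2c_1\jb{p'}^2\big)\le-c_2\jb{p'}^2 .
\end{equation}

Let $g=\int_0^1(1-t)P_tf_\lambda\,dt$.
The noise in \eqref{eq:sde} is additive and the drift has bounded derivatives, so the derivatives of the flow are bounded for $t\le1$.
Hence $g$ is smooth, $|g|+|\nabla g|\le C\jb{p'}$, and $Lg=\bar f_\lambda-f_\lambda$. On a cone, define
\[
u=g+\epsilon\Theta^\kappa,\qquad F=\hG+\hG^{-\kappa}u=G+O(1).
\]
Then
\[
LF=L\hG+\hG^{-\kappa}Lu+uL(\hG^{-\kappa})+2\Gamma(\hG^{-\kappa},u).
\]
We have $|u|\le C\jb{p'}^{2\kappa}$, $\jb{p'}\le C\nu$, $1\le\kappa\le2m$, and $|L\hG|+\Gamma(\hG)\le C\nu^{2-4m}$.
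For fixed small $\theta$ and large $\nu$, this implies
\begin{align*}
|uL(\hG^{-\kappa})|&\le C\nu^{-2}\hG^{-\kappa}\jb{p'}^2,\\
\tfrac14\theta\,\Gamma(F)+2\Gamma(\hG^{-\kappa},u)&\le\theta\Gamma(\hG)+C\hG^{-2\kappa}\Gamma(u),\\
\hG^{-\kappa}\Gamma(u)&\le C\nu^{-2}\big(\jb{p'}^2+\Theta^{\kappa-1}\Gamma(\Theta)\big).
\end{align*}
Combine these bounds with Lemma \ref{lem:avg}(2), \eqref{eq:W} and \eqref{eq:neg}.
Taking first $\theta$ small and then $\nu$ large, we obtain a cone on which
\[
LF+\tfrac14\theta\,\Gamma(F)\le-c\nu^{-2\kappa}.
\]
There, $Le^{sF}\le-cs\nu^{-2\kappa}e^{sF}$ for $0<s\le\theta/4$.

Let $\zeta$ be a cutoff for this cone, equal to $1$ on a cone $\mathcal C$, and put
\[
V_m=\zeta e^{sF}+V_{m-1}.
\]
On $\mathcal C$, the required bound on $LV_m$ is the sum of the bounds for the two terms.
Outside $\mathcal C$ we have $r_m\le Cr_{m-1}$. So for small $s$, we have $e^{sF}\le CV_{m-1}^{1/2}$ on the part of $\operatorname{supp}\zeta$ outside $\mathcal C$.
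The functions $L\zeta$ and $\Gamma(\zeta)$ are bounded, and $\Gamma(F)\le Cr_m^C$.
Thus $L(\zeta e^{sF})\le Cr_{m-1}^CV_{m-1}^{1/2}$ outside $\mathcal C$, and this is absorbed by the negative term in the bound for $LV_{m-1}$.
The estimates on $\log V_m$ and $\Gamma(\log V_m)$ follow by distinguishing the same two regions.
\end{proof}

\begin{thrm}\label{thm:main}
Consider a separated rotor network of depth $\ell$, with arbitrary $\gamma_b,T_b>0$.
\begin{enumerate}
\item There is a unique invariant probability measure $\mu$. It has a smooth density and full support.
\item There is $c>0$ with $\int e^{c|p|^2}d\mu<\infty$.
\item There are $c,C>0$ such that for all $x=(q,p)$ and $t\ge0$,
\[
\|P_t(x,\cdot)-\mu\|_{\mathrm{TV}}\le Ce^{C|p|^2}\exp\big(-c\,t^{1/(2\ell+1)}\big).
\]
If the network is strongly separated, then $1/(2\ell+1)$ can be replaced by $1/(2\ell)$.
\end{enumerate}
\end{thrm}

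\begin{proof}
By Proposition \ref{prop:irr}, the chain $P_1$ is Feller and irreducible with respect to Lebesgue measure. Hence all compact sets are petite \cite[Proposition 6.2.8]{MT}.
The function $V=V_\ell$ has compact sublevel sets. By Proposition \ref{prop:V}, there is a compact set $\Omega$ with
\[
LV\le-\varphi(V)+C1_\Omega,\qquad\varphi(v)=\frac{c\,v}{(C_0+\log v)^{\kappa_\ell}} .
\]
For large $C_0$, the function $\varphi$ is increasing and concave on $[1,\infty)$, and $\varphi'\to0$.

We apply the theorem of Douc, Fort and Guillin \cite[Theorems 3.2 and 3.4]{DFG}.
It shows that a process with an irreducible skeleton and such a drift inequality, with $V$ bounded on the closed petite set $\Omega$, has a unique invariant probability measure $\mu$, and that
\[
\int\varphi(V)\,d\mu<\infty,\qquad\|P_t(x,\cdot)-\mu\|_{\mathrm{TV}}\le CV(x)\,\varphi\big(H_\varphi^{-1}(t)\big)^{-1/2},
\]
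where $H_\varphi(v)=\int_1^vdw/\varphi(w)$.
Since $\log V$ is comparable to $\jb p^2$ and $H_\varphi(v)\le C(C_0+\log v)^{\kappa_\ell+1}$, this proves (2) and (3).
Smoothness and full support follow from Proposition \ref{prop:irr}.
\end{proof}

\begin{rem}
Chains of three or four rotors with baths at both ends are strongly separated and have depth one.
For trigonometric potentials, the theorem thus recovers the exponent $\frac12$ of \cite{CEP,CE4}.
\end{rem}

\end{document}
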